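\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\operatorname{Tr}}

\title[QHA and Interpolation]{Quantum Harmonic Analysis and Interpolation in the Bergman and Hardy Spaces of the Unit Ball}
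\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subset of the unit ball of $\C^n$ is interpolating for the Hardy space $H^p$, or for a weighted Bergman space $\cA^p_\alpha$, where $p<\infty$, if and only if it is dual bounded. The interpolation can always be done by a bounded linear operator. This extends theorems of Shapiro--Shields and Schuster--Seip to several variables and removes the loss of exponent from a theorem of Amar. We also show that the equivalence fails for $\cA^2(\D^3)$ and $H^2(\D^6)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Werner's quantum harmonic analysis (QHA) \cite{W84} extends translations and convolutions from functions to operators. Since the work of Fulsche \cite{F20}, it has become a standard way of handling Toeplitz operators. Dawson, Dewage, Mitkovski and \'Olafsson \cite{DDMO} carried it over to the Bergman space of the unit ball $\B^n$; see \cite{DDO26,DFO,MO26} for later developments. Their central device is a family of radial operators $\Phi_\beta$, defined for every real $\beta>-1$, through which a change of the Bergman weight becomes a convolution. They let $\beta\to\infty$ in order to approximate operators. We solve an interpolation problem, and one estimate in the proof can be expressed through the same family for small negative $\beta$.

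A set $\Lambda$ is \emph{dual bounded} for a space of holomorphic functions if data supported at a single point of $\Lambda$ can be interpolated with a uniform bound. In a Hilbert space this says that the normalized reproducing kernels are uniformly minimal, whereas $\Lambda$ is \emph{interpolating} when they form a Riesz sequence. On the unit disc the two properties are equivalent. This is due to Carleson \cite{C58} for $H^\infty$, to Shapiro and Shields \cite{SS61} for $H^p$, and to Schuster and Seip \cite{SS98} for the Bergman spaces. The proofs rest on Blaschke products or on Seip's density theorem \cite{S93}, and neither is available when $n\geq2$. The equivalence is not a formal one, since it fails in the Paley--Wiener space \cite{SS00}.

On the ball, Thomas \cite{T87} showed that dual bounded sets for the Hardy spaces satisfy the Carleson measure condition. Amar \cite{A08,A09} proved that a dual bounded set for $H^p(\B^n)$ is interpolating for $H^q(\B^n)$, with a linear extension operator, whenever $1\leq q<p$. This left two questions open (see also \cite{AH10}): can one take $q=p$, and does every interpolating set for $H^p(\B^n)$ admit a bounded linear extension operator? To our knowledge the first was open for all $n\geq 2$ and $1<p<\infty$, including $p=2$, as was its counterpart for the Bergman spaces, whose interpolating sets were studied in \cite{JMT96}. A positive result for complete Pick spaces is given in \cite{CDH24}, but the Hardy and Bergman spaces of $\B^n$, $n\geq2$, are not of that type.

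Theorem~\ref{theo:main} answers both questions affirmatively, for the Hardy spaces and all standard weighted Bergman spaces, in every dimension and for every finite $p$. Theorem~\ref{theo:polydisc} shows that on polydiscs the first question has a negative answer, even for sets that satisfy the Carleson condition.

The proof on the ball uses a discrete Forelli--Rudin estimate, which can be derived from the operator inequality
\[
   \varphi_{-t}\ast\Phi\leq\frac{n+1}{t}\,\Phi_{-t},\qquad 0<t<1,
\]
written in the notation of \cite{DDMO}. The estimate implies that a dual bounded set becomes interpolating once the weight is shifted by $\eps$, at a cost of order $\eps^{-1+1/p}$. The same shift moves the restriction operator by only $O(\eps)$. The product of these quantities tends to zero, so the shift can be undone. For the Hardy space we construct a nonradial weight, adapted to $\Lambda$, that satisfies an inequality of the same kind.

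Several ingredients are borrowed. Multiplying a dual system by powers of the kernel and applying H\"older's inequality is the method of \cite{A08,A09}. The stability of surjectivity along a scale of spaces goes back to \v{S}ne\u{\i}berg \cite{Sn74}, and we implement it by the conjugation method of Coifman, Rochberg and Weiss \cite{CRW76}. The telescoping sum in Lemma~\ref{lem:hardy_gauge} is a device of Jones \cite{J83}. The polydisc example combines H\"ormander's use of the Koszul complex \cite{H67b} with the residue argument behind the Cayley--Bacharach theorem \cite[Chap.~5]{GH78}.

Section~\ref{sec:prelim} fixes notation and states the classical results that we use. The operator inequality is proved in Section~\ref{sec:QHA}, and the perturbation argument in Section~\ref{sec:extension}. Sections~\ref{sec:ball} and~\ref{sec:polydisc} contain the theorems on the ball and on the polydisc. Appendix~\ref{sec:thomas} gives a short proof of the theorem of Thomas, and Appendix~\ref{sec:table} lists the notation.

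\section{Preliminaries}\label{sec:prelim}

Write $\delta(z)=1-|z|^2$, and let $v$ and $\sigma$ be the normalized Lebesgue measures on $\B^n$ and on the sphere $\Sp$. For $\alpha>-1$ put
\[
   d\mu_\alpha=C_\alpha\delta^\alpha\,dv,\qquad C_\alpha=\frac{\Gamma(n+1+\alpha)}{n!\,\Gamma(\alpha+1)},
\]
and let $\cA^p_\alpha$ be the space of holomorphic functions in $L^p(\mu_\alpha)$. We include the Hardy spaces by setting $\mu_{-1}=\sigma$ and $\cA^p_{-1}=H^p(\B^n)$. We write $\nu=n+1+\alpha$, and $p'$ for the conjugate exponent of $p$. The letters $C$ and $c$ denote positive constants that may change from line to line. The facts below for which no other source is given can be found in \cite{R80,Z05}.

\subsection{Projections and M\"obius maps}
For $\alpha\geq-1$ and $1<p<\infty$, the operator
\[
   P_\alpha f(z)=\int\frac{f(w)}{(1-\ip zw)^{\nu}}\,d\mu_\alpha(w)
\]
is a bounded projection of $L^p(\mu_\alpha)$ onto $\cA^p_\alpha$. For $\alpha>-1$, the Forelli--Rudin theorem \cite[Thm.~2.11]{Z05} states that
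\begin{equation}\label{eq:FR}
   P_\alpha\text{ is bounded on }L^p(\delta^\gamma dv)\quad\text{if}\quad 0<\gamma+1<p(\alpha+1).
\end{equation}
By interpolation with change of measure, the bound is locally uniform in $\gamma$.

Let $\tau_a$ be the involutive automorphism of $\B^n$ that exchanges $0$ and $a$. Then $|\tau_a(z)|$ defines an invariant metric, and
\begin{equation}\label{eq:moebius}
   \delta(\tau_a(z))=\frac{\delta(a)\delta(z)}{|1-\ip za|^2}.
\end{equation}
For $0<p<\infty$ and $\alpha\geq-1$, the formula
\[
   U_af(z)=\delta(a)^{\nu/p}(1-\ip za)^{-2\nu/p}f(\tau_a(z))
\]
defines an involutive isometry of $\cA^p_\alpha$. In particular $\delta(a)^{\nu/p}|f(a)|=|U_af(0)|\leq\|f\|$.

A set $\Lambda\subset\B^n$ is \emph{separated} if there is $\rho>0$ such that $|\tau_a(b)|\geq\rho$ for distinct $a,b\in\Lambda$. The sub-mean value inequality on the disjoint balls $\tau_a(\frac\rho2\B^n)$ then gives
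\begin{equation}\label{eq:submean}
   \sum_{a\in\Lambda}\delta(a)^{n+1+\gamma}|F(a)|^p\leq C\int_{\B^n}|F|^p\delta^\gamma\,dv
\end{equation}
for holomorphic $F$. Here $C$ depends only on $n$, $\rho$ and an upper bound for $|\gamma|$.

We will use throughout the functions
\[
   h_a(z)=\frac{\delta(a)}{1-\ip za}.
\]
They satisfy $h_a(a)=1$, $|h_a|\leq2$ and $\operatorname{Re}h_a>0$. Their positive powers are therefore bounded and holomorphic.

\subsection{Interpolating sets and dual bounded sets}
Given $\Lambda\subset\B^n$, define the restriction map on $\cA^p_\alpha$ by
\[
   Rf=\big(\delta(a)^{\nu/p}f(a)\big)_{a\in\Lambda},
\]
and let $e_a$ denote the standard unit vectors of $\ell^p(\Lambda)$.

\begin{definition}\label{def:interpolating}
The set $\Lambda$ is \emph{interpolating} for $\cA^p_\alpha$ if $R(\cA^p_\alpha)\supset\ell^p(\Lambda)$. It is \emph{dual bounded} with constant $M\geq 1$ if for every $a\in\Lambda$ there is $g_a\in\cA^p_\alpha$ with $Rg_a=e_a$ and $\|g_a\|\leq M$.
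\end{definition}

\begin{lemma}\label{lem:dual}
The set $\Lambda$ is dual bounded with constant $M$ if and only if for every $a\in\Lambda$ there is $F_a\in\cA^p_\alpha$ such that
\[
   \|F_a\|\leq M,\qquad F_a(0)=1,\qquad F_a(\tau_a(b))=0\quad\text{for }b\in\Lambda\setminus\{a\}.
\]
In that case $\Lambda$ is separated, and hence countable.
\end{lemma}

\begin{proof}
The correspondence is $F_a=U_ag_a$. On $|z|\leq\frac12$ we have $|F_a|\leq CM$, so $|F_a(z)-1|\leq CM|z|$ there by the Schwarz lemma. Thus $|\tau_a(b)|\geq c/M$ for $b\neq a$.
\end{proof}

\subsection{Real analysis on the sphere}
The function $d(z,w)=|1-\ip zw|^{1/2}$ satisfies the triangle inequality on the closed ball and is a metric on $\Sp$. Its balls $Q(\eta,r)\subset\Sp$ have measure comparable to $r^{2n}$ for $0<r\leq2$ \cite[Section~5.1]{R80}. For $a\in\B^n$ put
\[
   r_a=\delta(a)^{1/2},\qquad \zeta_a=a/|a|,\qquad Q_a=Q(\zeta_a,r_a),
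\]
where $\zeta_0\in\Sp$ is arbitrary. Since $d(a,\zeta_a)^2=1-|a|$, we have
\begin{equation}\label{eq:basic}
   r_a/\sqrt2\leq d(a,\zeta_a)\leq\min\{r_a,\,d(a,z)\},\qquad z\in\overline{\B^n}.
\end{equation}
The Poisson--Szeg\H{o} measure of $a$ is the probability measure
\[
   d\omega_a=r_a^{-2n}\psi_a\,d\sigma,\qquad\text{where}\quad \psi_a(z)=|h_a(z)|^{2n}=\Big(\frac{r_a}{d(z,a)}\Big)^{4n}.
\]
It satisfies $F(a)=\int F\,d\omega_a$ for $F\in H^1$.

We call $\Lambda$ a \emph{Carleson set} if
\begin{equation}\label{eq:carleson}
   \sum_{b\in\Lambda,\ d(b,z)\leq r}r_b^{2n}\leq C_\Lambda r^{2n},\qquad z\in\overline{\B^n},\ r>0.
\end{equation}
Summing over dyadic shells then gives
\begin{equation}\label{eq:tail}
   \sum_{b\in\Lambda,\ d(b,z)\geq r}\frac{r_b^{2n}}{d(b,z)^{4n}}\leq Cr^{-2n}.
\end{equation}

We need three standard results. Below, $u_Q$ is the mean of $u$ over a ball $Q$, and $\mathrm{BMO}$ is defined by means of these balls.
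\begin{enumerate}
\item[(S1)] (Carleson--H\"ormander \cite{H67a}; see \cite[Chap.~5]{Z05}.) If $\Lambda$ is a Carleson set and $1<q<\infty$, then
\[
   \sum_{a\in\Lambda}\delta(a)^n\Big(\int|G|\,d\omega_a\Big)^q\leq C\int|G|^q\,d\sigma,
\]
with $C$ depending only on $n$, $q$ and $C_\Lambda$. Moreover, $R:H^p\to\ell^p(\Lambda)$ is bounded for $0<p<\infty$.
\item[(S2)] (John--Nirenberg; see \cite{CW77}.) There are $\gamma,C>0$, depending only on $n$ and an upper bound for $\|u\|_{\mathrm{BMO}}$, such that $\int_Qe^{\gamma|u-u_Q|}\,d\sigma\leq C\sigma(Q)$ for every ball $Q$.
\item[(S3)] (Weighted Calder\'on--Zygmund theory; see \cite{LR02,WW21}.) If $1<p<\infty$ and $w$ is a Muckenhoupt $A_p$ weight for the balls $Q$, then the Szeg\H{o} projection $P_{-1}$ is bounded on $L^p(w\,d\sigma)$. The bound depends only on $n$, $p$ and the $A_p$ constant of $w$.
\end{enumerate}

The next result is proved in Appendix~\ref{sec:thomas}.

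\begin{proposition}[Thomas \cite{T87}]\label{prop:thomas}
If $\Lambda$ is dual bounded for $H^p(\B^n)$, where $0<p<\infty$, then $\Lambda$ is a Carleson set.
\end{proposition}

\section{QHA and the operators \texorpdfstring{$\Phi_{-t}$}{Phi(-t)}}\label{sec:QHA}

All operators in this section act on the unweighted space $\cA^2=\cA^2_0$. Its reproducing kernel is $K_w(z)=(1-\ip zw)^{-n-1}$, and $k_w=K_w/\|K_w\|$.

\subsection{Convolutions of operators}
We recall the formalism of \cite{DDMO}. Let $\pi$ be the discrete series representation of $\mathrm{SU}(n,1)$ on $\cA^2$, and put $\tpi(g)S=\pi(g)S\pi(g)^{-1}$. Let $\Phi$ be the orthogonal projection onto the constants. The translate $\tpi(g)\Phi$ depends only on $z=g\cdot0$. It is the projection onto $\C k_z$, and we denote it by $\tpi(z)\Phi$. With $d\lambda=\delta^{-n-1}dv$, the convolutions
\[
   f\ast\Phi=\int_{\B^n}f(z)\,\tpi(z)\Phi\,d\lambda(z),\qquad (S\ast\Phi)(z)=\Tr\big(S\,\tpi(z)\Phi\big)=\ip{Sk_z}{k_z}
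\]
are the Toeplitz operator with symbol $f$ and the Berezin transform of $S$. Both preserve positivity.

For $\beta>-1$ let $\varphi_\beta=C_\beta\delta^{n+1+\beta}$. The operator $\Phi_\beta$ of \cite{DDMO} acts on the homogeneous polynomials of degree $k$ as the scalar $C_\beta(-\beta)_k/(n+1)_k$, where $(x)_k$ is the rising factorial. The binomial series gives
\begin{equation}\label{eq:Phi}
   \ip{\Phi_\beta K_w}{K_z}=C_\beta(1-\ip zw)^\beta,\qquad\text{and hence}\qquad \Phi_\beta\ast\Phi=\varphi_\beta.
\end{equation}

\subsection{An operator inequality}
For $-1<\beta<0$ all the eigenvalues of $\Phi_\beta$ are positive, so $\Phi_\beta$ can serve as a majorant.

\begin{lemma}\label{lem:majorant}
For $0<t<1$ we have $\displaystyle\varphi_{-t}\ast\Phi\leq\frac{n+1}{t}\,\Phi_{-t}$.
\end{lemma}

\begin{proof}
Both operators are radial. On the homogeneous polynomials of degree $k$, the eigenvalue of $\varphi_{-t}\ast\Phi$ is
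\[
   C_{-t}(n+k)\int_0^1x^{n+k-1}(1-x)^{n+1-t}\,dx=C_{-t}\frac{\Gamma(n+1+k)\,\Gamma(n+2-t)}{\Gamma(2n+2+k-t)}.
\]
Dividing by the eigenvalue of $\Phi_{-t}$, we get
\[
   \frac{\Gamma(t)\,\Gamma(n+2-t)}{n!}\cdot\frac{\Gamma(n+1+k)^2}{\Gamma(k+t)\,\Gamma(2n+2+k-t)}.
\]
The second factor is at most $1$ because $\log\Gamma$ is convex. The first is at most $(n+1)/t$ because $\Gamma(t)\leq1/t$ and $\Gamma(n+2-t)\leq(n+1)!$.
\end{proof}

\begin{proposition}\label{prop:discrete}
Let $\Lambda$ be separated. There is a constant $A$, depending only on $n$ and $\rho$, such that for $0<t<1$,
\begin{equation}\label{eq:operator}
   \sum_{a\in\Lambda}\varphi_{-t}(a)\,\tpi(a)\Phi\leq\frac At\,\Phi_{-t}.
\end{equation}
Consequently,
\begin{equation}\label{eq:scalar}
   \sum_{a\in\Lambda}\Big(\frac{\delta(z)}{\delta(a)}\Big)^t|h_a(z)|^{2n+2}\leq\frac At,\qquad z\in\B^n.
\end{equation}
\end{proposition}

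\begin{proof}
For $F\in\cA^2$ we have $\ip{(\tpi(a)\Phi)F}{F}=\delta(a)^{n+1}|F(a)|^2$. By \eqref{eq:submean} with $\gamma=n+1-t$, the left side of \eqref{eq:operator} is at most $C\,\varphi_{-t}\ast\Phi$. Lemma~\ref{lem:majorant} now gives \eqref{eq:operator}. Convolving with $\Phi$ and using \eqref{eq:Phi}, we obtain
\[
   \sum_{a\in\Lambda}\varphi_{-t}(a)\frac{\delta(a)^{n+1}\delta(z)^{n+1}}{|1-\ip za|^{2n+2}}\leq\frac At\,\varphi_{-t}(z),
\]
which is \eqref{eq:scalar}.
\end{proof}

The scalar inequality \eqref{eq:scalar} is a discrete Forelli--Rudin estimate with explicit dependence on $t$. Sharp integral estimates of this kind appear in \cite{L15}.

The operator inequality already shows how dual boundedness improves under a shift of the weight. The following statement is not needed later, but it also covers the spaces below the Hardy space. For any $\nu>0$, let $G^\nu$ be the Gram matrix with entries $\delta(a)^{\nu/2}\delta(b)^{\nu/2}(1-\ip ab)^{-\nu}$, $a,b\in\Lambda$, viewed as a form on finitely supported vectors. Dual boundedness in the associated Hilbert space means that $G^\nu\geq M^{-2}e_ae_a^*$ for every $a$.

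\begin{corollary}
Let $\nu>0$ and let $\Lambda$ be separated. If $G^\nu\geq M^{-2}e_ae_a^*$ for every $a\in\Lambda$, then $G^{\nu+t}\geq tA^{-1}M^{-2}I$ for $0<t<1$.
\end{corollary}

\begin{proof}
Put $x_a(b)=(\delta(b)/\delta(a))^{t/2}h_a(b)^{n+1}$, so that $x_a(a)=1$. Testing \eqref{eq:operator} on linear combinations of the $K_b$ gives $G^t\geq\frac tA\sum_ax_ax_a^*$. Writing $\circ$ for the Schur product, we get
\[
   G^{\nu+t}=G^t\circ G^\nu\geq\frac tA\sum_a(x_ax_a^*)\circ G^\nu\geq\frac{t}{AM^2}\sum_ae_ae_a^*.\qedhere
\]
\end{proof}

\section{Extension operators and change of weight}\label{sec:extension}

In this section $1<p<\infty$ and $\alpha\geq-1$ are fixed. We isolate the two properties of a weight that allow us to shift it and then to undo the shift. The first is modelled on \eqref{eq:scalar}.

\begin{definition}\label{def:gauge}
Let $\Lambda$ be finite and let $A,N,t_0>0$. A \emph{gauge} for $\Lambda$ with constants $(A,N,t_0)$ consists of a real function $u$ with $e^{t_0|u|}\in L^{p'}(\mu_\alpha)$ and real numbers $\kappa_a$, $a\in\Lambda$, such that the following hold.
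\begin{enumerate}
\item[(G1)] For $0<t\leq t_0$ we have, $\mu_\alpha$-almost everywhere,
\[
   \sum_{a\in\Lambda}e^{t(\kappa_a-u)}|h_a|^N\leq\frac At.
\]
\item[(G2)] For complex $s$ with $|s|\leq t_0$, the operator
\[
   R_sf=\Big(\delta(a)^{\nu/p}e^{-s\kappa_a}P_\alpha(e^{su}f)(a)\Big)_{a\in\Lambda}
\]
has norm at most $A$ from $L^p(\mu_\alpha)$ to $\ell^p(\Lambda)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:extension}
Let $\Lambda$ be dual bounded for $\cA^p_\alpha$ with constant $M$. Suppose that every finite subset of $\Lambda$ has a gauge with constants $(A,N,t_0)$. Then $R:\cA^p_\alpha\to\ell^p(\Lambda)$ is bounded, and there is a linear map $E:\ell^p(\Lambda)\to\cA^p_\alpha$ such that
\[
   RE=I\qquad\text{and}\qquad\|E\|\leq CM^p.
\]
The constant $C$ depends only on $n$, $p$, $\alpha$, $A$ and $t_0$.
\end{proposition}

\begin{proof}
Assume first that $\Lambda$ is finite. For $0<\eps\leq t_0/p'$ and $x\in\ell^p(\Lambda)$, define
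\[
   E_\eps x=\sum_{a\in\Lambda}x_a\,e^{\eps(\kappa_a-u)}\,h_a^{N/p'}g_a.
\]
By H\"older's inequality and (G1) with $t=p'\eps$,
\[
   |E_\eps x|\leq\Big(\sum_a|x_a|^p|g_a|^p\Big)^{1/p}\Big(\frac{A}{p'\eps}\Big)^{1/p'}.
\]
Integrating the $p$-th power shows that $E_\eps$ maps $\ell^p(\Lambda)$ into $L^p(\mu_\alpha)$, with
\begin{equation}\label{eq:cost}
   \|E_\eps\|\leq M(A/\eps)^{1/p'}.
\end{equation}
The function $e^{\eps u}E_\eps x$ belongs to $\cA^p_\alpha$, so it is fixed by $P_\alpha$. Since $Rg_a=e_a$ and $h_a(a)=1$, it follows that
\begin{equation}\label{eq:rightinverse}
   R_\eps E_\eps=I.
\end{equation}

Let $f\in L^p(\mu_\alpha)$. Then $e^{t_0|u|}f$ is integrable, so $s\mapsto R_sf$ is holomorphic for $|s|<t_0$. By (G2) and the Schwarz lemma,
\begin{equation}\label{eq:lipschitz}
   \|R_\eps-R_0\|\leq2A\eps/t_0.
\end{equation}
Combining \eqref{eq:cost}, \eqref{eq:rightinverse} and \eqref{eq:lipschitz}, we find that
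\[
   \|I-R_0E_\eps\|=\|(R_\eps-R_0)E_\eps\|\leq\frac{2A^{1+1/p'}}{t_0}\,M\eps^{1/p}.
\]
Take $\eps=cM^{-p}$, where $c\leq t_0/p'$ is so small that the right side is at most $\frac12$. Then $R_0E_\eps$ has an inverse of norm at most $2$. Since $R_0=RP_\alpha$, the operator
\[
   E=P_\alpha E_\eps(R_0E_\eps)^{-1}
\]
satisfies $RE=I$. By \eqref{eq:cost}, its norm is at most $CM^{1+p/p'}=CM^p$.

In general, let $\Lambda_k$ be finite sets increasing to $\Lambda$. Condition (G2) with $s=0$ shows that $\|R\|\leq A$. Let $E^{(k)}$ be the operator constructed for $\Lambda_k$, extended by zero to $\ell^p(\Lambda)$. These operators are uniformly bounded, $\ell^p(\Lambda)$ is separable and $\cA^p_\alpha$ is reflexive. Hence a subsequence converges in the weak operator topology to some $E$ with $\|E\|\leq CM^p$. Point evaluations are weakly continuous, so $RE=I$.
\end{proof}

\section{Interpolation on the unit ball}\label{sec:ball}

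It remains to construct gauges. We assume $1<p<\infty$ in the first two subsections.

\subsection{The Bergman spaces}

\begin{lemma}\label{lem:bergman_gauge}
Let $\alpha>-1$ and let $\Lambda$ be separated. Then $u=-\log\delta$ and $\kappa_a=u(a)$ form a gauge for every finite subset of $\Lambda$, with constants depending only on $n$, $p$, $\alpha$ and $\rho$.
\end{lemma}

\begin{proof}
Put
\[
   N=2n+2,\qquad t_0=\min\Big\{\frac12,\ \frac{\alpha+1}{2p},\ \frac{\alpha+1}{2p'}\Big\}.
\]
Then $e^{t_0|u|}=\delta^{-t_0}$ lies in $L^{p'}(\mu_\alpha)$, and (G1) is \eqref{eq:scalar}.

For $|s|\leq t_0$, the number $\gamma=\alpha+p\operatorname{Re}s$ stays in a compact subset of the range in \eqref{eq:FR}. Let $F=P_\alpha(\delta^{-s}f)$. By \eqref{eq:submean} and \eqref{eq:FR},
\[
   \|R_sf\|_p^p=\sum_a\delta(a)^{n+1+\gamma}|F(a)|^p\leq C\int|F|^p\delta^\gamma\,dv\leq C\int|\delta^{-s}f|^p\delta^\gamma\,dv=C\int|f|^p\delta^\alpha\,dv.
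\]
This is (G2).
\end{proof}

\subsection{The Hardy spaces}
The function $-\log\delta$ is infinite on the sphere. We replace it by $\sum_a\psi_a$, which is a smoothed count of the balls $Q_a$ that contain a given boundary point. In this subsection the constants depend only on $n$, $p$ and $C_\Lambda$.

\begin{lemma}\label{lem:scales}
Let $\Lambda$ be a Carleson set and let $0<r\leq2$.
\begin{enumerate}
\item For $z,w\in\overline{\B^n}$,
\[
   \sum_{b\in\Lambda,\ r_b\geq r}|\psi_b(z)-\psi_b(w)|\leq C\log\Big(2+\frac{d(z,w)}r\Big).
\]
\item For every ball $Q=Q(\eta,r)$,
\[
   \sum_{b\in\Lambda,\ r_b\leq r}\ \int_Q\psi_b\,d\sigma\leq C\sigma(Q).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $|d(z,b)-d(w,b)|\leq d(z,w)$, and both $d(z,b)$ and $d(w,b)$ are at least $r_b/\sqrt2$. The mean value theorem for $x\mapsto(r_b/x)^{4n}$ therefore gives
\[
   |\psi_b(z)-\psi_b(w)|\leq C\min\{1,d(z,w)/r_b\}\,\big(\psi_b(z)+\psi_b(w)\big).
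\]
If $2^{-k-1}<r_b\leq2^{-k}$, then $d(b,z)\geq2^{-k-2}$ and $\psi_b(z)\leq2^{-2nk}r_b^{2n}d(b,z)^{-4n}$. By \eqref{eq:tail}, the sum of $\psi_b(z)$ over these $b$ is bounded independently of $k$ and $z$. The sum in (1) is thus at most
\[
   C\sum_{k\geq0,\ 2^{-k}\geq r}\min\{1,2^kd(z,w)\}\leq C\log\Big(2+\frac{d(z,w)}r\Big).
\]

(2) Since $\int_\Sp\psi_b\,d\sigma=r_b^{2n}$, the points with $d(b,\eta)\leq2r$ contribute at most $Cr^{2n}$, by \eqref{eq:carleson}. For the remaining points and $\zeta\in Q$ we have $d(\zeta,b)\geq d(b,\eta)/2$. Hence $\psi_b(\zeta)\leq Cr^{2n}r_b^{2n}d(b,\eta)^{-4n}$, and the sum of these terms is bounded by \eqref{eq:tail}.
\end{proof}

\begin{lemma}\label{lem:hardy_gauge}
Let $\alpha=-1$ and let $\Lambda$ be a Carleson set. Then every finite subset of $\Lambda$ has a gauge, with constants depending only on $n$, $p$ and $C_\Lambda$.
\end{lemma}

\begin{proof}
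List the subset as $a_1,\dots,a_m$ with $|a_1|\leq\dots\leq|a_m|$, and use the subscript $j$ in place of $a_j$. Define
\[
   u=\sum_{i=1}^m\psi_i,\qquad u_j^-=\sum_{i<j}\psi_i,\qquad u_j^+=\sum_{i\geq j}\psi_i,\qquad\kappa_j=u_j^-(a_j).
\]
The function $u$ is bounded. Apply Lemma~\ref{lem:scales}(1) with $r=r_j$ and $w=a_j$. Since $d(\zeta,a_j)/r_j=|h_j(\zeta)|^{-1/2}$ and $|h_j|\leq2$, there is a constant $B$ such that
\begin{equation}\label{eq:coarse}
   |u_j^-(\zeta)-\kappa_j|\leq B\log\frac6{|h_j(\zeta)|},\qquad\zeta\in\Sp.
\end{equation}

\emph{Proof of} (G1). Let $0<t\leq1/B$. By \eqref{eq:coarse} we have $e^{t(\kappa_j-u)}\leq6|h_j|^{-1}e^{-tu_j^+}$ on $\Sp$. Also $|h_j|^{2n}=u_j^+-u_{j+1}^+$, where $u_{m+1}^+=0$. Therefore
\[
   \sum_je^{t(\kappa_j-u)}|h_j|^{2n+1}\leq6\sum_j(u_j^+-u_{j+1}^+)e^{-tu_j^+}\leq6\int_0^\infty e^{-tx}\,dx=\frac6t.
\]

\emph{Proof of} (G2). Given a ball $Q$ of radius $r\leq 2$, split $u$ according to whether $r_i\geq r$ or $r_i<r$. By Lemma~\ref{lem:scales}, the first part has bounded oscillation on $Q$, and the second is nonnegative with bounded mean. Hence $\|u\|_{\mathrm{BMO}}\leq C$.

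On $Q_j$ we have $|h_j|\geq\frac14$. So \eqref{eq:coarse} and Lemma~\ref{lem:scales}(2) give $|u_{Q_j}-\kappa_j|\leq C$. Let $Q_j^k=Q(\zeta_j,2^kr_j)$. Since $\sigma$ is doubling, it follows that $|u_{Q_j^k}-\kappa_j|\leq C(k+1)$. By \eqref{eq:basic} we have $d(\zeta,\zeta_j)\leq2d(\zeta,a_j)$, and so
\[
   \frac{d\omega_j}{d\sigma}\leq C\sum_{k\geq0}2^{-2nk}\,\frac{\mathbf 1_{Q_j^k}}{\sigma(Q_j^k)}.
\]
Using (S2) on each $Q_j^k$, we find a constant $\gamma>0$ such that
\begin{equation}\label{eq:exp}
   \int e^{\gamma|u-\kappa_j|}\,d\omega_j\leq C\sum_{k\geq0}2^{-2nk}e^{C\gamma(k+1)}\leq C.
\end{equation}

Let $q=(1+p)/2$. Choose $t_0\leq\min\{1/B,\gamma/q'\}$ so small that the weights $e^{-pxu}$, $|x|\leq t_0$, have uniformly bounded $A_p$ constants. This is possible by (S2). Let $|s|\leq t_0$ and $f\in L^p(\sigma)$, and put
\[
   x=\operatorname{Re}s,\qquad F=P_{-1}(e^{su}f)\in H^p,\qquad G=e^{-xu}|F|\quad\text{on }\Sp.
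\]
By (S3), $\|G\|_p\leq C\|f\|_p$. By H\"older's inequality and \eqref{eq:exp},
\[
   e^{-x\kappa_j}|F(a_j)|\leq\int e^{x(u-\kappa_j)}G\,d\omega_j\leq C\Big(\int G^q\,d\omega_j\Big)^{1/q}.
\]
Finally, (S1) with the exponent $p/q>1$ gives
\[
   \|R_sf\|_p^p\leq C\sum_j\delta(a_j)^n\Big(\int G^q\,d\omega_j\Big)^{p/q}\leq C\|G\|_p^p\leq C\|f\|_p^p.\qedhere
\]
\end{proof}

\subsection{A description of the interpolating sets}

\begin{theorem}\label{theo:main}
Let $n\geq1$, $0<p<\infty$ and $\alpha\geq-1$, so that $\cA^p_\alpha$ is a weighted Bergman space or the Hardy space of $\B^n$. For $\Lambda\subset\B^n$ the following are equivalent:
\begin{enumerate}
\item $\Lambda$ is dual bounded for $\cA^p_\alpha$.
\item $\Lambda$ is interpolating for $\cA^p_\alpha$.
\item The map $R:\cA^p_\alpha\to\ell^p(\Lambda)$ is bounded and has a bounded linear right inverse.
\end{enumerate}
\end{theorem}

\begin{proof}
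Clearly $(3)\Rightarrow(2)$. If (2) holds, the induced map $\ell^p(\Lambda)\to\cA^p_\alpha/\ker R$ has a closed graph and is therefore bounded. Applying it to the vectors $e_a$ gives (1).

Assume (1). The set $\Lambda$ is separated by Lemma~\ref{lem:dual}, and for $\alpha=-1$ it is a Carleson set by Proposition~\ref{prop:thomas}. If $p>1$, then (3) follows from Proposition~\ref{prop:extension}, together with Lemma~\ref{lem:bergman_gauge} when $\alpha>-1$ and Lemma~\ref{lem:hardy_gauge} when $\alpha=-1$.

The case $p\leq1$ is well known. Here $R$ is bounded by \eqref{eq:submean} or (S1), and $Ex=\sum_ax_ag_a$ satisfies $\|Ex\|^p\leq M^p\sum_a|x_a|^p$.
\end{proof}

For $p=2$, the adjoint of $R$ sends $e_a$ to the normalized reproducing kernel at $a$. The theorem then takes the following form.

\begin{corollary}
In $H^2(\B^n)$ and in $\cA^2_\alpha(\B^n)$, $\alpha>-1$, every uniformly minimal family of normalized reproducing kernels is a Riesz sequence.
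\end{corollary}

We also see that interpolating sets respect every inclusion between these spaces, borderline inclusions included. Earlier results of this type are in \cite{A09,JMT96}.

\begin{corollary}
Let $0<p,q<\infty$ and $\alpha,\beta\geq-1$, and suppose that $\cA^p_\alpha\subset\cA^q_\beta$. Then every interpolating set for $\cA^p_\alpha$ is interpolating for $\cA^q_\beta$.
\end{corollary}

\begin{proof}
The inclusion is bounded by the closed graph theorem. The functions $F_a$ of Lemma~\ref{lem:dual} are therefore bounded in $\cA^q_\beta$, and Theorem~\ref{theo:main} applies.
\end{proof}

\section{Interpolation on the polydisc}\label{sec:polydisc}

On a product of $m$ discs, the product of the estimates \eqref{eq:scalar} has a pole of order $m$ at $t=0$. For $p=2$ and $m\geq 2$ this is too large for the proof of Proposition~\ref{prop:extension}. We show that for $m=3$ the conclusion itself is false.

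\subsection{The \texorpdfstring{$\db$}{d-bar}-equation at the critical weight}
Give $\D^3$ the product of the Poincar\'e metrics. Let $dV$ be normalized Lebesgue measure, and in this section put
\[
   \Delta(z)=\delta(z_1)\delta(z_2)\delta(z_3),\qquad d\lambda=\Delta^{-2}dV.
\]
A $(0,q)$-form $f=\sum_Jf_J\,d\bar z_J$ has invariant length given by $|f|^2=\sum_J|f_J|^2\prod_{j\in J}\delta(z_j)^2$. For real $\nu$, let $\cE^q_\nu$ be the space of $(0,q)$-forms with
\[
   \|f\|_{(\nu)}^2=\int_{\D^3}|f|^2\Delta^\nu\,d\lambda<\infty.
\]
The Bergman space $\cA^2(\D^3)$ consists of the holomorphic functions in $\cE^0_2$. Its restriction map is $Rf=(\Delta(a)f(a))_{a\in\Lambda}$, and Definition~\ref{def:interpolating} applies without change.

\begin{lemma}\label{lem:dbar}
The equation $\db w=f$ has a smooth solution $w\in\cE^{q-1}_\nu$ in each of the following cases:
\begin{enumerate}
\item $1<\nu<3$, $q\geq1$, and $f\in\cE^q_\nu$ is smooth and $\db$-closed.
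\item $\nu=1$, $q=3$, and $f$ is smooth with compact support.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to find some solution in $\cE^{q-1}_\nu$. Indeed, the solution of least norm is also annihilated by the formal adjoint of $\db$, so it is smooth by elliptic regularity.

(1) On one disc, $\partial w/\partial\bar z=f$ is solved by
\[
   w(z)=\int_\D\frac{\delta(\xi)f(\xi)}{(z-\xi)(1-z\bar\xi)}\,dv(\xi).
\]
The kernel applied to $\delta f$ has modulus $|\tau_z(\xi)|^{-1}|1-z\bar\xi|^{-2}$. Its integral against $\delta(\xi)^{-x}$ is $O(\delta(z)^{-x})$ for $0<x<1$. By Schur's test it defines a bounded operator on $L^2(\delta^{\nu-2}dv)$ when $1<\nu<3$.

Hence, on the disc, the operator $T$ that gives the least solution is bounded from $(0,1)$-forms to functions. Let $\Pi$ be the orthogonal projection onto the holomorphic functions. Extend $T$ by zero on functions and $\Pi$ by zero on $(0,1)$-forms, so that $\db T+T\db=I-\Pi$. On $\D^3$, the bounded operator
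\[
   H=T\otimes I\otimes I+\Pi\otimes T\otimes I+\Pi\otimes\Pi\otimes T
\]
then satisfies $\db H+H\db=I-\Pi\otimes\Pi\otimes\Pi$ on products of test forms. Their span is dense in the graph norm of $\db$ because the metric is complete. Thus $f=\db Hf$ for every closed $f$ of positive degree.

(2) Write $f=f_0\,d\bar z_1\wedge d\bar z_2\wedge d\bar z_3$. We need functions $w_j$ with
\[
   \sum_j\frac{\partial w_j}{\partial\bar z_j}=f_0,\qquad\sum_j\int|w_j|^2\,\delta(z_j)^{-2}\Delta\,dV<\infty.
\]
By the Hahn--Banach and Riesz theorems, they exist provided that
\begin{equation}\label{eq:dualestimate}
   \Big|\int\phi f_0\,dV\Big|^2\leq C\sum_j\int\Big|\frac{\partial\phi}{\partial\bar z_j}\Big|^2\delta(z_j)^2\Delta^{-1}\,dV=C\|\db\phi\|_{(1)}^2,\qquad\phi\in C_c^\infty(\D^3).
\end{equation}

Let $\phi^\#(x)$ be the mean of $\phi$ over the torus $|z_j|=\tanh x_j$, $j=1,2,3$. In polar coordinates one sees that $\partial\phi^\#/\partial x_j$ is the mean of $2\delta(z_j)(\bar z_j/|z_j|)\,\partial\phi/\partial\bar z_j$. Since $dx_j=d|z_j|/\delta(z_j)$, we get
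\[
   \int_{[1,\infty)^3}|\nabla\phi^\#|^2\,dx\leq C\|\db\phi\|_{(1)}^2.
\]
The function $\phi^\#$ has bounded support. Reflect it in the three faces of this octant and apply Sobolev's inequality $\|\cdot\|_{L^6(\R^3)}\leq C\|\nabla\cdot\|_{L^2(\R^3)}$. This is the step that needs three factors. It shows that the functional
\[
   \ell(\phi)=\int_{[1,2]^3}\phi^\#\,dx
\]
satisfies $|\ell(\phi)|\leq C\|\db\phi\|_{(1)}$. This functional has a bounded, compactly supported density, and $\ell(F)=F(0)$ for holomorphic $F$.

For $a\in\D^3$ let $\tau_a$ act coordinatewise. The map
\[
   \phi\mapsto\Delta(a)^{1/2}\prod_j(1-z_j\bar a_j)^{-1}\,(\phi\circ\tau_a)
\]
preserves $\|\db\phi\|_{(1)}$. Composing it with $\Delta(a)^{-1/2}\ell$ gives functionals $\ell_a$. For $a$ in the support of $f_0$, their densities are uniformly bounded and supported in a fixed polydisc $D\Subset\D^3$. If $D$ is large enough, they satisfy
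\[
   |\ell_a(\phi)|\leq C\|\db\phi\|_{(1)},\qquad\ell_a(F)=F(a)\quad\text{for $F$ holomorphic on $D$}.
\]
By H\"ormander's $L^2$ estimate on bounded pseudoconvex domains \cite{H65}, there is a holomorphic $F$ on $D$ with $\|\phi-F\|_{L^2(D)}\leq C\|\db\phi\|_{(1)}$. Then
\[
   |F(a)|\leq|\ell_a(\phi)|+|\ell_a(\phi-F)|\leq C\|\db\phi\|_{(1)}
\]
on the support of $f_0$. Writing $\phi=F+(\phi-F)$ gives \eqref{eq:dualestimate}.
\end{proof}

\subsection{A dual bounded set that is not interpolating}
Let $Y=\D/\Gamma_0$ be a compact hyperelliptic Riemann surface of genus $7$. Let $\cL$ be the pullback of $\mathcal O(1)$ under the double cover $Y\to\mathbb P^1$. This line bundle has degree $2$ and no base points, and $\cL^6$ is the canonical bundle. The bundle $\cL\boxtimes\cL\boxtimes\cL$ on $Y^3$ is ample and has no base points. By Bertini's theorem, the zero sets of three generic sections meet transversally in a finite nonempty set.

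Lift these sections to $\D^3$, using a sixth root of $dz_1\wedge dz_2\wedge dz_3$ as a frame. We obtain a holomorphic map $\theta:\D^3\to\C^3$ such that
\begin{equation}\label{eq:automorphy}
   \theta\circ\gamma=j_\gamma\,\theta,\qquad|j_\gamma|^6=\frac{\Delta}{\Delta\circ\gamma},\qquad\gamma\in\Gamma_0^3,
\end{equation}
where the $j_\gamma$ are holomorphic scalar functions. Put $\Lambda=\theta^{-1}(0)$. This set is a finite union of orbits, so it is separated and $R$ is bounded. We have $\det\theta'\neq0$ on $\Lambda$. The function $|\theta|^2\Delta^{1/3}$ is invariant, hence bounded. Multiplication by a component of $\theta$ therefore maps $\cE^q_\nu$ into $\cE^q_{\nu+1/3}$.

\begin{lemma}\label{lem:isdual}
The set $\Lambda$ is dual bounded for $\cA^2(\D^3)$.
\end{lemma}

\begin{proof}
The unitary operators $f\mapsto(f\circ\gamma)\det\gamma'$ permute the coordinates of $Rf$ up to unimodular factors. As there are finitely many orbits, it suffices to find, for each $a\in\Lambda$, some $g\in\cA^2(\D^3)$ that equals $1$ at $a$ and vanishes on $\Lambda\setminus\{a\}$.

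We use forms with values in $\bigwedge^k\C^3$. Let $\iota$ be contraction of the values with $\theta$, so that $\iota^2=0$ and $\iota\db=\db\iota$. Off $\Lambda$, let $\varpi$ be exterior multiplication of the values by $\bar\theta/|\theta|^2$, so that $\iota\varpi+\varpi\iota=I$. Choose $\eta_0\in C_c^\infty(\D^3)$ equal to $1$ near $a$ and to $0$ near the other points of $\Lambda$. Define
\[
   \eta_k=\varpi\,\db\eta_{k-1},\qquad k=1,2,3.
\]
These are smooth $(0,k)$-forms with compact support in $\D^3\setminus\Lambda$. By induction, $\iota\db\eta_{k-1}=0$ and hence $\iota\eta_k=\db\eta_{k-1}$.

Using part (2) of Lemma~\ref{lem:dbar} once and part (1) twice, we find smooth forms with
\begin{align*}
   \db w_3&=\eta_3,& w_3&\in\cE^2_1\otimes\textstyle\bigwedge^3\C^3,\\
   \db w_2&=\eta_2-\iota w_3,& w_2&\in\cE^1_{4/3}\otimes\textstyle\bigwedge^2\C^3,\\
   \db w_1&=\eta_1-\iota w_2,& w_1&\in\cE^0_{5/3}\otimes\C^3.
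\end{align*}
Each right side is closed because $\db\eta_{k-1}=\iota\eta_k$ and $\iota^2=0$. For the same reason, $g=\eta_0-\iota w_1\in\cE^0_2$ is holomorphic. Since $w_1$ is smooth and $\theta$ vanishes on $\Lambda$, we have $g=\eta_0$ on $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:notinterpolating}
The set $\Lambda$ is not interpolating for $\cA^2(\D^3)$.
\end{lemma}

\begin{proof}
Suppose that it is. Let $P$ be the Bergman projection of $\D^3$, and put
\[
   R_sf=\big(\Delta(a)^{1+s}P(\Delta^{-s}f)(a)\big)_{a\in\Lambda}.
\]
By \eqref{eq:FR} in each variable and the sub-mean value inequality, the operators $R_s:L^2(dV)\to\ell^2(\Lambda)$ are uniformly bounded for $|s|\leq\frac14$. As in \eqref{eq:lipschitz}, $\|R_s-R_0\|\leq C|s|$. Surjectivity is an open condition, so $R_{-\eps}$ is surjective for some $0<\eps<\frac14$. Fix $a\in\Lambda$. We obtain a holomorphic function $g=P(\Delta^\eps f)$ with
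\[
   g(a)=1,\qquad g=0\text{ on }\Lambda\setminus\{a\},\qquad\int|g|^2\Delta^{-2\eps}\,dV<\infty.
\]
Since $\Delta^{2\eps-1}$ is integrable, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:integrable}
   \int|g|\,\Delta^{3/2}\,d\lambda=\int|g|\,\Delta^{-1/2}\,dV<\infty.
\end{equation}

Consider the $(0,2)$-form
\[
   \Omega=|\theta|^{-6}\big(\bar\theta_1\,d\bar\theta_2\wedge d\bar\theta_3+\bar\theta_2\,d\bar\theta_3\wedge d\bar\theta_1+\bar\theta_3\,d\bar\theta_1\wedge d\bar\theta_2\big).
\]
It is locally integrable, and it is $\db$-closed off $\Lambda$. Near each point of $\Lambda$ we may use $\theta$ as a coordinate system. The Bochner--Martinelli formula then gives a constant $c_0\neq0$ such that
\begin{equation}\label{eq:residue}
   \int\db\phi\wedge\Omega\wedge dz_1\wedge dz_2\wedge dz_3=c_0\sum_{b\in\Lambda}\frac{\phi(b)}{\det\theta'(b)},\qquad\phi\in C_c^\infty(\D^3).
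\end{equation}
By \eqref{eq:automorphy} we have $\gamma^*\Omega=j_\gamma^{-3}\Omega$. Hence $W=|\Omega|\Delta^{-1/2}$ is invariant under $\Gamma_0^3$. As $Y^3$ is compact, the integrals of $W\,d\lambda$ over geodesic balls of radius $1$ are uniformly bounded.

Let $\chi_L$ be smooth cutoffs with uniformly bounded invariant gradients, equal to $1$ where $\operatorname{dist}(z,0)\leq L$ and to $0$ where $\operatorname{dist}(z,0)\geq L+1$. Apply \eqref{eq:residue} to $\phi=\chi_Lg$. The invariant length of $dz_1\wedge dz_2\wedge dz_3$ is $\Delta$, so for large $L$,
\[
   \frac1{|\det\theta'(a)|}\leq C\int_{\operatorname{dist}(z,0)\geq L}|g|\,\Delta^{3/2}\,W\,d\lambda\leq C\int_{\operatorname{dist}(z,0)\geq L-1}|g|\,\Delta^{3/2}\,d\lambda.
\]
For the last step, bound $|g|\Delta^{3/2}$ at each point by a constant times its integral over the geodesic ball of radius $1$ about that point, and use Fubini's theorem. By \eqref{eq:integrable} the right side tends to $0$ as $L\to\infty$, which is a contradiction.
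\end{proof}

\begin{theorem}\label{theo:polydisc}
Each of the spaces $\cA^2(\D^m)$, $m\geq3$, and $H^2(\D^m)$, $m\geq6$, contains a uniformly minimal Bessel sequence of normalized reproducing kernels that is not a Riesz sequence. Thus each has a dual bounded set, with bounded restriction map, that is not interpolating.
\end{theorem}

\begin{proof}
For $\cA^2(\D^3)$ this is the content of Lemmas~\ref{lem:isdual} and~\ref{lem:notinterpolating}. The properties involved depend only on the Gram matrix of the normalized kernels. The map $z\mapsto(z_1,z_1,z_2,z_2,z_3,z_3)$ pulls the Szeg\H{o} kernel of $\D^6$ back to the Bergman kernel of $\D^3$, which settles the case of $H^2(\D^6)$. Appending zero coordinates does not change the Gram matrix.
\end{proof}

\subsection{Discussion}
The proof of Theorem~\ref{theo:main} gains the factor $\eps^{1/p}$, and this gain disappears at $p=\infty$. We do not decide whether dual boundedness implies interpolation for $H^\infty$ of the ball or of the polydisc; see \cite{BCL87} for the latter problem. Our results also leave open the spaces $\cA^2(\D^2)$ and $H^2(\D^m)$ with $2\leq m\leq5$. For $\cA^2(\D^2)$ both arguments just fail: the cost of shifting the weight is of order $\eps^{-1}$, and the Sobolev inequality used in Lemma~\ref{lem:dbar} has no counterpart in the plane.

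\appendix

\section{Dual bounded sets and the Carleson condition}\label{sec:thomas}

\begin{proof}[Proof of Proposition~\ref{prop:thomas}]
For a holomorphic function $F\not\equiv0$ on $\B^n$, let $m_F(r)$ be the mean of $\log|F|$ over the sphere of radius $r$. Let $Z_F$ be the invariant Laplacian of $\log|F|$, taken as a distribution with respect to $d\lambda$. It is a positive measure, and $Z_{F\circ\tau}(X)=Z_F(\tau X)$ for every automorphism $\tau$ and Borel set $X$. Green's formula for the invariant Laplacian (see \cite{St94}) states that, for a constant $c_n>0$,
\begin{equation}\label{eq:jensen}
   m_F(r)-m_F(r')=c_n\int_{r'}^rZ_F(x\B^n)\,\frac{(1-x^2)^{n-1}}{x^{2n-1}}\,dx,\qquad0<r'<r<1.
\end{equation}

Let $F=F_a$ be as in Lemma~\ref{lem:dual}, and let $\rho<1$ be a separation constant of $\Lambda$. Then $F(0)=1$, and $m_F(r)\leq\log M$ by Jensen's inequality. Letting $r'\to0$ and $r\to1$ in \eqref{eq:jensen} and using Fubini's theorem, we get
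\begin{equation}\label{eq:blaschke}
   \int_{\B^n}\delta^n\,dZ_F\leq C\log M.
\end{equation}
Suppose that $F(w)=0$. Then $F\circ\tau_w$ vanishes at the origin. Restricting it to complex lines through the origin shows that $m_{F\circ\tau_w}(r)-\log r$ is nondecreasing. Thus \eqref{eq:jensen} with $r=\rho/2$ and $r'=\rho/4$ gives
\[
   Z_F\big(\tau_w(\tfrac\rho2\B^n)\big)\geq c.\]
For $w=\tau_a(b)$, $b\in\Lambda\setminus\{a\}$, these balls are disjoint, and $\delta$ is comparable to $\delta(w)$ on each of them. By \eqref{eq:blaschke},
\begin{equation}\label{eq:invariantsum}
   \sup_{a\in\Lambda}\sum_{b\in\Lambda}\delta(\tau_a(b))^n<\infty.
\end{equation}

Now let $\Lambda'$ be a finite set of points $b\in\Lambda$ with $d(b,z)\leq r$. By \eqref{eq:basic}, the balls $Q_b$, $b\in\Lambda'$, lie in $\{\zeta\in\Sp:d(\zeta,z)<4r\}$, a set of measure at most $Cr^{2n}$. Selecting them greedily in order of decreasing radius, we find $\Lambda''\subset\Lambda'$ with two properties. The balls $Q_a$, $a\in\Lambda''$, are disjoint, and every $Q_b$ meets one of them with $r_a\geq r_b$.

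For such a pair we have $d(a,b)\leq4r_a$. Hence $r_b^{2n}\leq Cr_a^{2n}\delta(\tau_a(b))^n$ by \eqref{eq:moebius}. It now follows from \eqref{eq:invariantsum} that
\[
   \sum_{b\in\Lambda'}r_b^{2n}\leq C\sum_{a\in\Lambda''}r_a^{2n}\leq C\sum_{a\in\Lambda''}\sigma(Q_a)\leq Cr^{2n}.\qedhere
\]
\end{proof}

\section{Table of Notation}\label{sec:table}

\begin{center}
\begin{tabular}{|c|p{4.6in}|}
\hline
Notation & Description\\ \hline
$\delta$, $\Delta$ & $1-|z|^2$, and its product over the three factors of $\D^3$.\\ \hline
$\cA^p_\alpha$, $P_\alpha$ & Weighted Bergman space and its projection; for $\alpha=-1$, the Hardy space and the Szeg\H{o} projection.\\ \hline
$\tau_a$ & Involution exchanging $0$ and $a$.\\ \hline
$h_a$, $\psi_a$ & $\delta(a)/(1-\ip za)$ and $|h_a|^{2n}$.\\ \hline
$R$, $g_a$ & Restriction map and dual system; see Definition~\ref{def:interpolating}.\\ \hline
$d$, $r_a$, $Q_a$, $\omega_a$ & Nonisotropic distance, and the radius, boundary ball and Poisson--Szeg\H{o} measure attached to $a$.\\ \hline
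$\Phi$, $\Phi_\beta$, $\varphi_\beta$ & Radial operators and functions with $\Phi_\beta\ast\Phi=\varphi_\beta$; see Section~\ref{sec:QHA}.\\ \hline
$u$, $\kappa_a$, $R_s$ & A gauge and its shifted restriction maps; see Definition~\ref{def:gauge}.\\ \hline
$\cE^q_\nu$ & Weighted $L^2$ space of $(0,q)$-forms on $\D^3$; see Section~\ref{sec:polydisc}.\\ \hline
\end{tabular}
\end{center}

\end{document}
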